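\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{esint}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{examples}{Examples}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\drift}{{\rm drift}\,}
\numberwithin{equation}{section}

\begin{document}

\title[A Wiener test for strong solutions]{A Wiener test for strong solutions of SDEs with measurable diffusion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for strong solvability of It\^{o} SDEs in dimension $d\geq3$ with a measurable non-degenerate scalar diffusion coefficient, provided that at each scale the coefficient is comparably rough in all directions. The condition is an Osgood test along a Brownian path or, equivalently, the divergence of a Wiener-type series. It involves neither derivatives nor smallness. For arbitrary measurable scalar coefficients the test remains sufficient, and we obtain an explicit necessary condition, which bounds sharply the size of the set where the coefficient can be discontinuous or rough in all directions.
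\end{abstract}

\subjclass[2020]{60H10 (primary), 60J60, 31C15, 35R05 (secondary)}
\keywords{Stochastic differential equations, strong solutions, discontinuous diffusion coefficients, Wiener test, capacity}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}
We ask exactly when the It\^{o} SDE
\begin{equation}
\label{sde}
dX_t=\sigma(X_t)\,dW_t,\quad X_0=x\in\R^d,
\end{equation}
has a strong solution. Here $d\geq3$, $W$ is a $d_1$-dimensional Brownian motion, and $\sigma$ is a Borel field of $d\times d_1$ matrices that is isotropic and non-degenerate:
\begin{equation}
\label{iso}
\sigma(x)\sigma(x)^\top=s(x)^2I,\qquad \Lambda^{-1}\leq s(x)\leq\Lambda,\quad x\in\R^d.
\end{equation}
The basic case is that of a scalar coefficient $\sigma=sI$. Every solution of \eqref{sde} is a time-changed Brownian motion, so the weak theory is elementary. The problem is to decide whether the solution is a function of $W$.

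There are two classical families of sufficient conditions, both valid for general matrices. The first restricts the modulus of continuity $\omega$ of $\sigma$. Under a concavity assumption, Watanabe and Yamada \cite{WY} proved pathwise uniqueness when
\begin{equation}
\label{wy}
\int_0^1\frac{r\,dr}{\omega(r)^2}=\infty.
\end{equation}
The second restricts the size of $\nabla\sigma$ and allows discontinuities. Krylov treated $\nabla\sigma$ in $L^d$ and in Morrey classes \cite{K1,K2}; see also Champagnat-Jabin \cite{CJ}. Boutiah and Kinzebulatov \cite{BK}, developing the compactness method of \cite{RZ,KM}, proved strong existence when $|\nabla\sigma|$ is form-bounded,
\begin{equation}
\label{fbd}
\||\nabla\sigma|\varphi\|_2^2\leq\delta\|\nabla\varphi\|_2^2+c_\delta\|\varphi\|_2^2,\quad\varphi\in C_c^\infty(\R^d),
\end{equation}
with small $\delta$. Luo and Zhao \cite{LZ} allow in addition a form-bounded drift, and obtain a flow of homeomorphisms and conditional pathwise uniqueness.

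In the opposite direction there are counterexamples. These include the example of Krylov-Zvonkin \cite{ZK} at a single starting point, Barlow's one-dimensional equations \cite{B}, the degenerate equations of \cite{WY,S}, and the recent equations with singular drift of Hess-Childs--Rowan \cite{HR} and of \cite{LZ}. They limit what can be assumed about a class of coefficients, but say little about a given $\sigma$. The criterion of Veretennikov-Krylov \cite{VK} does apply to a given $\sigma$, but it is expressed through the Wiener chaos expansion of the solution. The closest precedent for our result is the work of Le Jan and Raimond \cite{LR} on homogeneous isotropic Brownian vector fields. There the distance between two solutions is a one-dimensional diffusion, and Feller's test decides the question. For \eqref{sde} this distance is not a Markov process.

The purpose of this paper is to give a criterion in terms of the local oscillation of $\sigma$.

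\begin{enumerate}
\item[(a)] We formulate two tests, an Osgood test along a Brownian path and a Wiener-type test, and prove that they are equivalent. They imply strong existence and unconditional pathwise uniqueness for all starting points outside a set of zero capacity.

\item[(b)] If the tests fail, $\sigma$ is scalar (or, more generally, satisfies ($\mathbf R$) below), and $\sigma$ is comparably rough in all directions, then there is no strong solution from any starting point.

\item[(c)] For \textit{every} measurable scalar $\sigma$ we obtain an explicit necessary condition. It shows that a local form of \eqref{wy} must hold at almost every point, and that the points where $\sigma$ is discontinuous in all directions must form a set of zero capacity.
\end{enumerate}

We do not treat drifts, time-dependent coefficients or anisotropic $\sigma\sigma^\top$, so our results do not contain those of \cite{K2,BK,LZ}. Within the class \eqref{iso} they show how far the hypotheses of these papers can be relaxed.

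\subsection{Main result}
Let $|\cdot|$ be the Euclidean norm of a matrix, and put $r_k:=2^{-k}$. Define the local oscillation of $\sigma$ and the associated potentials by
$$
\theta(x,r):=\Big(\fint_{B_r(x)}|\sigma(y)-\sigma(x)|^2dy\Big)^{\frac12},\quad\theta(x,0):=0,\qquad V_k(x):=\frac{\theta(x,r_k)^2}{r_k^2}.
$$

\begin{definition}
We say that $\sigma$ passes the \textit{Osgood test} if, for a.e.\ $x\in\R^d$ and almost every path $B$ of the standard Brownian motion in $\R^d$, the only continuous solution $\rho\geq0$ of
\begin{equation}
\label{ode}
\rho_t^2=\int_0^t\theta(x+B_u,\rho_u)^2du,\quad t\geq0,
\end{equation}
is $\rho\equiv0$.
\end{definition}

If $\theta(x,r)$ is replaced by $\omega(r)$, this becomes \eqref{wy}.

A sequence $\{\mu_k\}_{k\geq0}$ of non-negative measures in $H^{-1}(\R^d)$ is called \textit{admissible} if the functions $(1-\Delta)^{-1}\mu_k$ increase or decrease with $k$ and converge in $H^1(\R^d)$ to a non-zero limit. For instance, one can take $\mu_k=\mu\neq0$.

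\begin{definition}
A sequence $U=\{U_k\}_{k\geq0}$ of bounded non-negative functions passes the \textit{Wiener test} if
\begin{equation}
\label{wiener}
\sum_{k=0}^\infty\big\langle\mu_k,(1-\Delta+U_k)^{-1}\mu_k\big\rangle=\infty\quad\text{for every admissible }\{\mu_k\}.
\end{equation}
We say that $\sigma$ passes the Wiener test if $V=\{V_k\}$ does.
\end{definition}

For the converse part of the theorem we need two conditions. Put
$$
\sigma_k:=(1-r_k^2\Delta)^{-d}\sigma,\qquad\delta_zf:=f(\cdot+z)-f,\qquad A_k:=\{z\in\R^d\mid r_k/4\leq|z|\leq2r_k\}.
$$
Thus $\sigma_k$ is a mollification of $\sigma$ at scale $r_k$.

\begin{itemize}
\item[($\mathbf R$)] For all $x,y\in\R^d$,
$$
|(\sigma(x)-\sigma(y))^\top(x-y)|^2\leq\tfrac13|\sigma(x)-\sigma(y)|^2|x-y|^2.
$$
\item[($\mathbf N$)] There is $N<\infty$ such that, for all $k\geq0$, $z\in A_k$ and $\varphi\in H^1$,
$$
\langle V_k,\varphi^2\rangle\leq N\big(r_k^{-2}\langle|\delta_z\sigma_k|^2,\varphi^2\rangle+\|\varphi\|_{H^1}^2\big).
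$$
\end{itemize}

Since $d\geq3$, condition ($\mathbf R$) holds for every scalar $\sigma$, and more generally whenever $\sigma$ takes values in a linear space of conformal matrices. Condition ($\mathbf N$) is a relative form-bound with an arbitrary constant. It says that the oscillation of $\sigma$ at scale $r_k$ can be seen in every direction, and is not carried mainly by much finer scales.

\begin{examples}
1.~If \eqref{fbd} holds with some $\delta<\infty$, then $\langle V_k,\varphi^2\rangle\leq C\|\varphi\|^2_{H^1}$. So ($\mathbf N$) holds and $\sigma$ passes the Wiener test.

2.~Lacunary series. Let $c_j>0$, $\limsup c_{j+1}/c_j<2$, and let $\sigma=sI$, where
\begin{equation}
\label{lac}
s(x)=s_0+\sum_{j=0}^\infty c_j2^{-j}\sum_{i=1}^d\cos(2^jx_i)
\end{equation}
and $s_0$ is large. Then ($\mathbf N$) holds, and the Wiener test reads $\sum_k(c_0^2+\dots+c_k^2)^{-1}=\infty$. The nowhere differentiable Weierstrass function ($c_j=1$) passes it, while $c_j=\log(j+2)$ does not.

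3.~Singularities on a compact set. Let $K$ be a porous compact set, i.e.\ every ball $B_r(x)$, $x\in K$, $r\leq1$, contains a ball of radius $cr$ disjoint from $K$. Fix $0\leq\alpha<1$, $\varepsilon>0$ and a non-zero radial $0\leq\psi\in C_c^\infty(B_{1/4})$. Let $\sigma=sI$,
\begin{equation}
\label{whit}
s(x)=1+\varepsilon\sum_Q\ell_Q^\alpha\,\psi\Big(\frac{x-x_Q}{\ell_Q}\Big),
\end{equation}
where $Q$ runs over the Whitney cubes of $\R^d\setminus K$ with side $\ell_Q\leq1$, and $x_Q$ is the centre of $Q$. Then ($\mathbf N$) holds.

If $\alpha=0$, then $\sigma$ is discontinuous on $K$ and $|\nabla\sigma|\leq C\varepsilon/\dist(\cdot,K)$ outside $K$. However small $\varepsilon$ is, $\sigma$ passes the tests if and only if $K$ has zero Newtonian capacity. For general $\alpha$, if $K$ is Ahlfors regular of dimension $D<d$, then $\sigma$ passes the tests if and only if $D\leq d-2+2\alpha$.

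The claims in examples 2 and 3 are verified in Appendix \ref{app}.
\end{examples}

\begin{theorem}
\label{thm1}
Let $d\geq3$ and let $\sigma$ be a Borel matrix field satisfying \eqref{iso}. The following are true:
\begin{itemize}
\item[(i)] $\sigma$ passes the Osgood test if and only if it passes the Wiener test.

\item[(ii)] If $\sigma$ passes these tests, then for every $x$ outside a Borel set of zero Newtonian capacity SDE \eqref{sde} has a strong solution on $[0,\infty[$, and pathwise uniqueness holds among all solutions.

\item[(iii)] If $\sigma$ fails these tests and satisfies {\rm($\mathbf R$)} and {\rm($\mathbf N$)}, then for every $x\in\R^d$ and every $T>0$ SDE \eqref{sde} has no strong solution on $[0,T]$.
\end{itemize}
In particular, for a scalar coefficient satisfying {\rm($\mathbf N$)}, each of the two tests is necessary and sufficient for strong solvability.
\end{theorem}

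\begin{remark}
\label{sharp_rem}
The exceptional set in (\textit{ii}) can be non-empty. The Krylov-Zvonkin matrix, i.e.\ multiplication by the quaternion $x/|x|$ in $\R^4$, satisfies \eqref{iso}, \eqref{fbd} and ($\mathbf R$), but there is no strong solution starting at $0$; see \cite{ZK} and \cite[Example 1]{BK}.

Condition ($\mathbf N$) cannot be dropped from (\textit{iii}). Keep only $i=1$ in \eqref{lac} and take $c_j=2^{j/4}$. The tests fail (Appendix \ref{app}). However, $s=s(x_1)$ is $\frac34$-H\"{o}lder continuous, so the one-dimensional theorem of Yamada-Watanabe \cite{YW} determines the first coordinate of $X$, and hence all of them.
\end{remark}

\subsection{About the proof of Theorem \ref{thm1}}
1.~Let $X$, $Y$ be two solutions driven by the same $W$. For scalar $\sigma$ the distance $R=|X-Y|$ is a time-changed Bessel process of dimension $d$. Pathwise uniqueness fails when the clock $\int|\sigma(X)-\sigma(Y)|^2dt$ is fast enough for $R$ to pass through infinitely many dyadic scales in finite time. The difficulty is that the pair $(X,Y)$ is a degenerate diffusion with measurable coefficients. It could a priori concentrate where the clock is atypically slow or fast.

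2.~We do not estimate the law of the pair. We work with the occupation densities of $Y$ alone, weighted by functions of the pair. They solve equations with constant coefficients. The main estimate, Proposition \ref{prop_energy}, says that the energies of the densities belonging to different scales of $R$ are summable. It uses no regularity of $\sigma$.

3.~Pairing these densities with monotone sequences of potentials shows that $R$ cannot leave zero when the Wiener series diverges (Proposition \ref{prop_conf}), and escapes from zero when it converges (Proposition \ref{prop_esc}). Both statements also apply to the solutions of \eqref{ode}, which gives (\textit{i}). The lower bound on the clock needed for (\textit{iii}) comes from a Lyapunov function built from the resolvents of $\sigma$ (Proposition \ref{prop_loc}).

4.~The summation in Proposition \ref{prop_energy} relies on the symmetry of the Laplacian. This is the main obstacle to an extension to general elliptic matrices.

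\section{Explicit tests}

The next theorem does not assume ($\mathbf N$). Fix any $M\geq1$ and define the \textit{lower oscillation}
$$
\underline\theta_k(x):=\inf_{z\in A_k}\Big(\fint_{B_{Mr_k}(x)}|\delta_z\sigma_k(y)|^2dy\Big)^{\frac12}.
$$
It measures the oscillation of $\sigma$ near $x$ at scale $r_k$ in the direction where $\sigma$ oscillates least.

\begin{theorem}
\label{thm2}
Let $d\geq3$ and let $\sigma$ be a Borel matrix field satisfying \eqref{iso}.
\begin{itemize}
\item[(i)] If $\sum_k\big(1+\int_{B}V_k\,dx\big)^{-1}=\infty$ for every ball $B$, then $\sigma$ passes the Wiener test.

\item[(ii)] Assume {\rm($\mathbf R$)}. If \eqref{sde} has a strong solution on $[0,T]$ for some $x$ and some $T>0$, then for every finite measure $\mu\geq0$, $\mu\neq0$, and every $k_0\geq0$,
\begin{equation}
\label{wolff}
\sum_{k=k_0}^\infty\int_{\R^d}\frac{\mu(B_{r_k}(y))}{r_k^{d-2}\,\underline\theta_k(y)^2}\,\mu(dy)=\infty.
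\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}
\label{cor1}
Under the assumptions of Theorem \ref{thm2}(ii):
\begin{itemize}
\item[(i)] For a.e.\ $y\in\R^d$ and every $k_0$, one has $\sum_{k\geq k_0}r_k^2\,\underline\theta_k(y)^{-2}=\infty$.
\item[(ii)] For $0\leq\alpha<1$, the set $\{y\mid\liminf_kr_k^{-\alpha}\underline\theta_k(y)>0\}$ has zero capacity for the kernel $|y|^{-(d-2+2\alpha)}$. In particular, its Hausdorff dimension is at most $d-2+2\alpha$.
\end{itemize}
\end{corollary}

Assertion (\textit{i}) is a pointwise converse to the Watanabe-Yamada theorem. Assertion (\textit{ii}) with $\alpha=0$ says that a strongly solvable equation can have discontinuities in all directions only on a polar set. By example 3, the dimension bound is attained for every $\alpha$.

\section{Notations and auxiliary results}

\subsection{Notations}
\begin{itemize}
\item We write $\langle f,h\rangle$ for $\int_{\R^d}fh\,dx$ and for the duality between $H^{-1}$ and $H^1$. Put $(f,h):=\langle\nabla f,\nabla h\rangle+\langle f,h\rangle$ and $\|f\|^2:=(f,f)$.

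\item For a sequence $U$ of bounded non-negative functions, put
$$
\E_k^U[\varphi]:=\|\varphi\|^2+\langle U_k,\varphi^2\rangle,\qquad\|\mu\|_{U,k}^2:=\langle\mu,(1-\Delta+U_k)^{-1}\mu\rangle.
$$
Then $\|\cdot\|_{U,k}$ is the norm dual to $(\E_k^U)^{1/2}$. In particular, $\|\mu\|_{U,k}\leq\|\mu\|_{H^{-1}}$, and $\|\mu\|^2_{U,k}\leq\int\mu^2U_k^{-1}dx$ if $\mu$ is a function (with $0/0=0$).

\item Let $g$ be the Bessel kernel of $(1-\Delta)^{-d}$, a multiple of $|x|^{d/2}K_{d/2}(|x|)$, and let $g_r:=r^{-d}g(\cdot/r)$. The standard properties of the Macdonald function give $\nabla^2g\in L^1$ and
\begin{equation}
\label{g}
0<g\leq Ce^{-|x|/2},\qquad|\nabla g|\leq g,\qquad0<(1-\Delta)g\leq Cg.
\end{equation}
We have $\sigma_k=g_{r_k}*\sigma$, so $|\nabla^i\sigma_k|\leq Cr_k^{-i}$ for $i=0,1,2$.

\item The constants $c,C>0$ may change from line to line. They never depend on the scale indices $k$, $m$, $n$ or on the initial distance between two solutions.
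\end{itemize}

\subsection{The potentials $V_k$}

\begin{lemma}
\label{lem_V}
For all $k\in\mathbb Z$ and $\varphi\in H^1$:
\begin{itemize}
\item[(a)] $V_k\leq Cr_k^{-2}$, $V_{k+1}\leq CV_k$, and $|\sigma(x)-\sigma(y)|^2\leq Cr_k^2(V_k(x)+V_k(y))$ if $|x-y|\leq r_k$;
\item[(b)] $\E^V_k[\varphi]\leq C\E^V_{k+1}[\varphi]$;
\item[(c)] the function $G_k(y):=\sup_{|h|\leq2r_k}|\nabla\sigma_k(y+h)|$ satisfies $\langle G_k^2,\varphi^2\rangle\leq C\E^V_k[\varphi]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first two bounds are immediate. For the third, average the triangle inequality over $B_{r_k/2}(\frac{x+y}2)\subset B_{r_k}(x)\cap B_{r_k}(y)$.

(b) We have $\langle V_k,\varphi^2\rangle=r_k^{-2}\fint_{|h|<r_{k+1}}\|\varphi\,\delta_{2h}\sigma\|_2^2\,dh$, and
$$
\|\varphi\,\delta_{2h}\sigma\|_2\leq\|\varphi\,\delta_h\sigma\|_2+\|\varphi(\cdot-h)\delta_h\sigma\|_2\leq2\|\varphi\,\delta_h\sigma\|_2+C|h|\|\nabla\varphi\|_2.
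$$

(c) Since $\int\nabla g=0$, we may subtract $\sigma(y)$ from $\sigma$ when computing $\nabla\sigma_k(y+h)$. By \eqref{g} and Cauchy-Schwarz,
$$
G_k(y)^2\leq Cr_k^{-2}\int g_{r_k}(z)|\delta_z\sigma(y)|^2dz\leq C\sum_{j\geq0}2^{(d+2)j}e^{-2^{j-2}}V_{k-j}(y).
$$
By (b), $\E^V_{k-j}\leq C^j\E^V_k$, and the resulting series converges.
\end{proof}

\subsection{Monotone sequences of potentials}
We call $w\in H^1$ a \textit{Bessel potential} if $(1-\Delta)w\geq0$. Then $w\geq0$, and $(w,f)\geq0$ for all $0\leq f\in H^1$. So, two Bessel potentials $w\geq w'$ satisfy Cartan's inequality (cf.\ \cite{L})
\begin{equation}
\label{cartan}
\|w-w'\|^2\leq(w,w-w')\leq\|w\|^2-\|w'\|^2.
\end{equation}
Hence a bounded monotone sequence of Bessel potentials converges in $H^1$, and its increments are square summable.

Given $U$ and $m\geq0$, define recursively
\begin{equation}
\label{rec}
u_m:=g,\qquad(1-\Delta+U_k)u_k=U_ku_{k-1},\qquad\phi_k:=u_{k-1}-u_k\qquad(k>m).
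\end{equation}

\begin{lemma}
\label{lem_rec}
The $u_k$ are decreasing Bessel potentials, $(1-\Delta)u_k=U_k\phi_k$ for $k>m$, and
\begin{equation}
\label{phi_sum}
\sum_{k>m}\E_k^U[\phi_k]\leq\|g\|^2.
\end{equation}
If $U$ passes the Wiener test, then $u_k\to0$ in $H^1$ for every $m$. If $U$ fails it, then the series \eqref{wiener} converges for an admissible sequence whose potentials decrease.
\end{lemma}

\begin{proof}
We have $(1-\Delta+U_k)\phi_k=(1-\Delta)u_{k-1}$ and $(1-\Delta)u_k=U_k\phi_k$. By induction and the maximum principle, $\phi_k\geq0$ and $u_k$ is a Bessel potential. Also $\E^U_k[\phi_k]=(u_{k-1},\phi_k)$, so \eqref{phi_sum} follows from \eqref{cartan}.

Suppose that $u_k\not\to0$ for some $m$. Then $\mu_k:=(1-\Delta)u_{k\vee m}$ is admissible, its potentials decrease, and $\|\mu_k\|_{U,k}^2\leq\langle U_k,\phi_k^2\rangle$ for $k>m$. So the series \eqref{wiener} converges.

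It remains to show that this happens if \eqref{wiener} converges for an admissible $\{\mu_k\}$ with potentials $w_k\uparrow w_\infty$. Since $u_{k-1}$ is a Bessel potential,
$$
(w_k,u_k)=(w_k,u_{k-1})-\langle\mu_k,\phi_k\rangle\geq(w_{k-1},u_{k-1})-\|\mu_k\|_{U,k}\,\E_k^U[\phi_k]^{\frac12}.
$$
Therefore, for all $n>m$,
$$
(w_\infty,u_n)\geq(w_n,u_n)\geq(w_m,g)-\|g\|\Big(\sum_{k>m}\|\mu_k\|_{U,k}^2\Big)^{\frac12}.
$$
The right-hand side tends to $(w_\infty,g)>0$ as $m\to\infty$. So $u_n\not\to0$ if $m$ is large.
\end{proof}

\subsection{Weak solutions}
\label{weak_sect}
By the Dambis-Dubins-Schwarz theorem, a solution of \eqref{sde} is a Brownian motion $x+B$ time-changed by the inverse of $\int_0^\cdot s^{-2}(x+B_u)du$. Conversely, this time change produces a weak solution. By Cherny's theorem \cite{C}, uniqueness in law implies that the joint law $\mathbf P_x$ of $(X,W)$ is unique. It is a Borel function of $x$.

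Let $\mathbf Q_x$ be the law of a triple $(X,Y,W)$ in which $(X,W)$ and $(Y,W)$ have law $\mathbf P_x$, and $X$, $Y$ are conditionally independent given $W$. Under $\mathbf Q_x$, both $X$ and $Y$ solve \eqref{sde} in a common filtration \cite{YW}. For $0<T\leq\infty$ consider the Borel set
$$
\mathcal N_T:=\{x\mid\mathbf Q_x(X_t=Y_t\text{ for all }t<T)<1\}.
$$
By \cite{YW,C}, three properties are equivalent: $x\notin\mathcal N_T$, pathwise uniqueness up to time $T$, and strong existence up to time $T$. For $x\notin\mathcal N_\infty$ the solution is $F(x,W)$, with $F$ jointly Borel.

\begin{lemma}
\label{lem_01}
If $\mathcal N_T\neq\R^d$ for some $0<T<\infty$, then $\mathcal N_\infty$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Let $x_0\notin\mathcal N_T$ and $t<T/2$. Then $\mathbf P_{x_0}(X_t\in\mathcal N_{T/2})=0$, since otherwise we could follow one solution up to time $t$, continue according to $\mathbf Q_{X_t}$, and violate pathwise uniqueness. By the time change, $x_0+B$ spends zero time in $\mathcal N_{T/2}$ before time $T/(2\Lambda^2)$. So $\mathcal N_{T/2}$ is a null set.

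Now let $x\notin\mathcal N_{T/2}$. The occupation measure of $X$ is absolutely continuous, so there are $0=t_0<t_1<\dots\uparrow\infty$ with $t_{i+1}-t_i<T/2$ and $\mathbf P_x(X_{t_i}\in\mathcal N_{T/2})=0$. Conditioning successively at the times $t_i$ gives $x\notin\mathcal N_\infty$.
\end{proof}

\section{PDE estimates}

\subsection{Weighted occupation densities}
We call $Y$ an \textit{isotropic martingale} if
$$
dY_t=\Sigma_t\,dW_t,\qquad\Sigma_t\Sigma_t^\top=s_t^2I,\qquad\Lambda^{-1}\leq s_t\leq\Lambda,
$$
and the law $\nu$ of $Y_0$ is in $H^{-1}$. All processes are progressively measurable. Fix $\lambda>0$. For a bounded process $\eta$ define the finite signed measure $[\eta]$ by
$$
\langle[\eta],\varphi\rangle:=\mathbf E\int_0^\infty e^{-\lambda t}\eta_t\,\varphi(Y_t)\,dt.
$$
A \textit{weight} is an It\^{o} process $0\leq\Psi\leq1$ with $d\Psi=-\kappa\,dt+\xi\cdot dW$, where $\kappa$ and $\xi$ are bounded. Put
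$$
q_\Psi:=\tfrac12[s^2\Psi],\qquad q:=\tfrac12[s^2],\qquad\langle\nu_\Psi,\varphi\rangle:=\mathbf E\,\Psi|_{t=0}\,\varphi(Y_0).
$$
Note that $0\leq\nu_\Psi\leq\nu$.

\begin{lemma}
\label{lem_eq}
Every $[\eta]$ has a density in $L^2$, and $[\eta\eta']^2\leq[\eta^2][\eta'^2]$ a.e. For every weight $\Psi$ we have $q_\Psi\in H^1$ and
\begin{equation}
\label{fp}
\langle\nabla q_\Psi,\nabla\varphi\rangle+\lambda\langle[\Psi],\varphi\rangle+\langle[\kappa],\varphi\rangle=\langle\nu_\Psi,\varphi\rangle+\langle[\Sigma\xi],\nabla\varphi\rangle,\quad\varphi\in H^1.
\end{equation}
\end{lemma}

\begin{proof}
For $\varphi\in C_b^2$, It\^{o}'s formula for $e^{-\lambda t}\Psi_t\varphi(Y_t)$ gives \eqref{fp} with the first term written as $-\langle q_\Psi,\Delta\varphi\rangle$. Put $c_0:=2\lambda\Lambda^{-2}$, so that $\lambda[\Psi]\geq c_0q_\Psi$. Taking $\Psi=1$ and $\varphi=(c_0-\Delta)^{-1}f$ with $0\leq f\in C_c^\infty$, we get $0\leq q\leq(c_0-\Delta)^{-1}\nu\in L^2$. So all $[\eta]$ are in $L^2$. The ratio $[\eta]/[1]$ is a conditional expectation of $\eta$, which gives the Cauchy-Schwarz inequality. The equation now shows that $\Delta q_\Psi\in H^{-1}$. Hence $q_\Psi\in H^1$, and \eqref{fp} follows by density.
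\end{proof}

We write $(f,h)_0:=\langle\nabla f,\nabla h\rangle+c_0\langle f,h\rangle$, and $\|\cdot\|_0$ for the corresponding norm. If $\varphi\geq0$, the first two terms in \eqref{fp} add up to at least $(q_\Psi,\varphi)_0$. In particular, $\|q\|\leq C\|\nu\|_{H^{-1}}$.

\subsection{Energy inequality}
A \textit{separation process} is a continuous process $R\geq0$ with non-random $R_0$ such that
\begin{equation}
\label{sep}
d(R^2)=\beta\,dt+\zeta\cdot dW,\qquad\beta\geq0\text{ is bounded},\qquad|\zeta|^2\leq\tfrac43R^2\beta.
\end{equation}
Put $\gamma:=\frac1{44}$ and
$$
I_k:=\mathbf 1_{\{r_k/4\leq R\leq2r_k\}},\qquad J_k:=\mathbf 1_{\{r_k/2\leq R\leq r_k\}},\qquad\Psi_k:=(1+R^2/r_k^2)^{-\gamma}.
$$
Each $\Psi_k$ is a weight. We denote its coefficients by $\kappa_k$, $\xi_k$, and put $q_k:=q_{\Psi_k}$.

\begin{proposition}
\label{prop_energy}
Let $Y$ be an isotropic martingale and $R$ a separation process. Then $\kappa_k\geq0$, and the numbers
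$$
e_k:=r_k^{-2}\langle[\beta I_k],[I_k]\rangle+\|[\Sigma\xi_k]\|_2^2
$$
satisfy
$$
\sup_{k\geq0}\|q_k\|^2+\sum_{k\geq0}e_k\leq C(\lambda,\Lambda)\|\nu\|_{H^{-1}}^2.
$$
\end{proposition}

\begin{proof}
Step 1. Put $S:=R^2$ and $v:=S/(r_k^2+S)\in[0,1]$. By It\^{o}'s formula and \eqref{sep},
$$
\kappa_k=\frac{\gamma\Psi_k}{r_k^2+S}\Big(\beta-\frac{(1+\gamma)|\zeta|^2}{2(r_k^2+S)}\Big)\geq\frac{\gamma\Psi_k\beta}{4(r_k^2+S)},\qquad
|\xi_k|^2=\frac{\gamma^2\Psi_k^2|\zeta|^2}{(r_k^2+S)^2}\leq\frac{16}3\gamma\,\kappa_k\Psi_kv.
$$
The ratio $\Psi_{k+22}/\Psi_k=(1+(4^{22}-1)v)^{-\gamma}$ is a convex function of $v$, equal to $1$ at $v=0$ and to $\frac12$ at $v=1$. Hence $\Psi_kv\leq2(\Psi_k-\Psi_{k+22})$, and so
$$
|\xi_k|^2\leq\tfrac14\kappa_k(\Psi_k-\Psi_{k+22}).
$$
Put $p_k:=q_k-q_{k+22}\geq0$. By Cauchy-Schwarz,
\begin{equation}
\label{flux}
|[\Sigma\xi_k]|^2\leq\tfrac12[\kappa_k]p_k.
\end{equation}
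Moreover, $\kappa_k\geq cr_k^{-2}\beta I_k$ and $\Psi_k-\Psi_{k+22}\geq cI_k$. Thus $e_k\leq C\langle[\kappa_k],p_k\rangle$.

Step 2. By \eqref{fp} and \eqref{flux}, for $0\leq\varphi\in H^1$,
\begin{equation}
\label{test}
(q_k,\varphi)_0+\langle[\kappa_k],\varphi\rangle\leq\langle\nu,\varphi\rangle+\tfrac12\langle[\kappa_k],p_k\rangle+\tfrac14\|\varphi\|_0^2.
\end{equation}
The choice $\varphi=q_k\geq p_k$ gives the bound on $\|q_k\|$. Next, take $\varphi=p_k$ and use
$$
2(q_k,p_k)_0=\|q_k\|_0^2-\|q_{k+22}\|_0^2+\|p_k\|_0^2.
$$
We obtain
$$
\langle[\kappa_k],p_k\rangle\leq2\langle\nu,q_k-q_{k+22}\rangle+\|q_{k+22}\|_0^2-\|q_k\|_0^2.
$$
The right-hand side telescopes, so its partial sums are bounded by $C\|\nu\|_{H^{-1}}^2$.
\end{proof}

\subsection{Confinement and escape}

\begin{proposition}[Confinement]
\label{prop_conf}
Assume that $V$ passes the Wiener test. Let $X$, $Y$ be isotropic martingales and $R$ a separation process such that $R_0=0$, $|X-Y|\leq R$ and
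\begin{equation}
\label{upper}
\beta J_k\leq Cr_k^2\big(V_k(X)+V_k(Y)\big),\quad k\geq0.
\end{equation}
Then $R\equiv0$ a.s.
\end{proposition}

\begin{proof}
Take $\lambda=\Lambda^2/2$, so that $c_0=1$. In this proof, $e_k$ denotes the sum of the numbers given by Proposition \ref{prop_energy} for $(Y,R)$ and for $(X,R)$. Fix $m\geq d$ and define $u_k$, $\phi_k$ by \eqref{rec} with $U=V$. These functions and their Laplacians are bounded, so they are continuous.

Step 1. We claim that $\phi_k^*(x):=\sup_{|y-x|\leq r_k}\phi_k(y)$ satisfy
\begin{equation}
\label{max}
\sum_{k>m}\langle V_k,(\phi_k^*)^2\rangle\leq C.
\end{equation}
Set $\phi_j:=r_m^2g$ for $m-d<j\leq m$; then $\E^V_j[\phi_j]\leq C$ for these $j$. Let $k>m$ and $k-d<j\leq k$. By Lemma \ref{lem_rec}, Lemma \ref{lem_V}(a) and \eqref{g}, we have $(1-\Delta)\phi_j\leq Cr_k^{-2}\phi_{j-1}$. Hence
$$
\phi_j\leq C(1-r_k^2\Delta)^{-1}(\phi_j+\phi_{j-1}).
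$$
Iterating $d$ times, we get $\phi_k\leq Cg_{r_k}*f$ with $f:=\phi_{k-d}+\dots+\phi_k$. Since $|\nabla g|\leq g$, the same bound holds for $\phi_k^*$. Now $V_k\leq Cr_k^{-2}$ and $\|g_{r_k}*f-f\|_2\leq Cr_k\|\nabla f\|_2$, so
$$
\langle V_k,(\phi_k^*)^2\rangle\leq C\E_k^V[f]\leq C\sum_{j=k-d}^k\E_j^V[\phi_j].
$$
Together with \eqref{phi_sum}, this gives \eqref{max}.

Step 2. Let $\Omega_k$ be the set of $(t,\omega)$ where $V_k(Y)\geq V_k(X)$, and put $b:=r_k^{-2}[\beta J_k\mathbf 1_{\Omega_k}]$. By \eqref{upper}, $b\leq CV_k[I_k]$. Therefore $b^2\leq CV_kr_k^{-2}[\beta I_k][I_k]$, and
$$
\langle b,\phi_k\rangle\leq Ce_k^{\frac12}\langle V_k,(\phi_k^*)^2\rangle^{\frac12}.
$$
On the complement of $\Omega_k$ we use $J_k\phi_k(Y)\leq J_k\phi_k^*(X)$ and argue in the same way with the occupation densities of $X$. Thus
\begin{equation}
\label{clock}
r_k^{-2}\langle[\beta J_k],\phi_k\rangle\leq Ce_k^{\frac12}\langle V_k,(\phi_k^*)^2\rangle^{\frac12}.
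\end{equation}

Step 3. Fix a smooth non-decreasing function $\chi$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[1,\infty[$. The coefficients of the weight $\chi_k:=\chi(R^2/r_k^2)$ satisfy $|\kappa|+|\xi|^2\leq Cr_k^{-2}\beta J_k$, and $\chi_k$ vanishes at $t=0$. Put $\hat q_k:=q_{\chi_k}$. By \eqref{fp} and \eqref{clock},
$$
(\hat q_k,\phi_k)\leq Ce_k^{\frac12}\big(\langle V_k,(\phi_k^*)^2\rangle^{\frac12}+\|\phi_k\|\big).
$$
On the other hand, $\hat q_k\leq\hat q_{k+1}\leq q$ and the $u_k$ are Bessel potentials. Summation by parts gives
$$
\sum_{k=m+1}^n(\hat q_k,\phi_k)=(\hat q_{m+1},g)+\sum_{k=m+1}^{n-1}(\hat q_{k+1}-\hat q_k,u_k)-(\hat q_n,u_n)\geq(\hat q_{m+1},g)-(q,u_n).
$$
By Lemma \ref{lem_rec}, $u_n\to0$ in $H^1$. Using \eqref{phi_sum} and \eqref{max}, we arrive at
$$
\langle\hat q_{m+1},(1-\Delta)g\rangle\leq C\Big(\sum_{k>m}e_k\Big)^{\frac12}.
$$
Let $m\to\infty$. Since $(1-\Delta)g>0$, monotone convergence gives $[\mathbf 1_{\{R>0\}}]=0$. By continuity, $R\equiv0$.
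\end{proof}

\begin{proposition}[Escape]
\label{prop_esc}
Let $\lambda=1/(2\Lambda^2)$, and let $Y$ be an isotropic martingale with standard Gaussian initial law $\nu$. Let $R^\varepsilon$, $0<\varepsilon\leq1$, be separation processes with $R_0^\varepsilon=\varepsilon$, such that $R_t^\varepsilon\to0$ in probability as $\varepsilon\downarrow0$, for every $t$. Assume that there are $\bar p_k^{\,\varepsilon}\in H^1$ with
\begin{equation}
\label{lower}
\bar p_k^{\,\varepsilon}\geq[J_k^\varepsilon],\qquad\sup_\varepsilon\sum_{k\geq0}\E_k^U[\bar p_k^{\,\varepsilon}]<\infty.
\end{equation}
Then $U$ passes the Wiener test.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem_rec}, there are measures $\mu_k$ with potentials $w_k\downarrow w_\infty\neq0$ and $\sum_k\|\mu_k\|_{U,k}^2<\infty$. By \eqref{cartan}, $\sum_k\|w_{k-1}-w_k\|^2<\infty$. We omit the index $\varepsilon$; no constant below depends on it.

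Step 1. Put $\tilde q_k:=q-q_k=q_{1-\Psi_k}$. By the choice of $\lambda$, $\lambda[1-\Psi_k]\leq\tilde q_k$. Since $\kappa_k\geq0$, identity \eqref{fp} for the weight $1-\Psi_k$ gives
$$
(\tilde q_k,\varphi)\geq\big(1-(1+\varepsilon^2/r_k^2)^{-\gamma}\big)\langle\nu,\varphi\rangle-e_k^{\frac12}\|\varphi\|,\quad0\leq\varphi\in H^1.
$$
Take $\varphi=w_{k-1}-w_k$ for $m<k\leq n$, and $\varphi=w_n$ for $k=n+1$. Add these inequalities, sum by parts, and let $n\to\infty$. By Proposition \ref{prop_energy},
\begin{equation}
\label{esc1}
\langle\nu,w_\infty\rangle\leq(\tilde q_{m+1},w_m)+\sum_{k>m}\langle\mu_k,q_k-q_{k+1}\rangle+C\Big(\sum_{k>m}\|w_{k-1}-w_k\|^2\Big)^{\frac12}.
\end{equation}

Step 2. We have $\Psi_k-\Psi_{k+1}\leq\min\{(r_k/R)^{2\gamma},R^2/r_{k+1}^2\}$. Separating the regions $R\geq1$ and $r_i/2\leq R\leq r_i$, we get
$$
q_k-q_{k+1}\leq4^{-\gamma k}q+C\sum_{i\geq0}4^{-\gamma|i-k|}\bar p_i.
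$$
By \eqref{lower} and Cauchy-Schwarz,
\begin{equation}
\label{esc2}
\sum_{k>m}\langle\mu_k,q_k-q_{k+1}\rangle\leq C4^{-\gamma m}+C\Big(\sum_{k>m}\sum_{i\geq0}4^{-\gamma|i-k|}\|\mu_k\|_{U,i}^2\Big)^{\frac12}.
$$
The double series over all $k,i\geq0$ converges, because
$$
\|\mu_k\|_{U,i}^2\leq2\|\mu_i\|_{U,i}^2+2\|w_k-w_i\|^2\leq2\|\mu_i\|_{U,i}^2+2|i-k|\sum_{i\wedge k<l\leq i\vee k}\|w_{l-1}-w_l\|^2.
$$

Step 3. By \eqref{esc1} and \eqref{esc2}, we can fix $m$ such that
$$
(\tilde q_{m+1},w_m)\geq\tfrac12\langle\nu,w_\infty\rangle>0\quad\text{for all }\varepsilon.
$$
But $\tilde q_{m+1}\to0$ in $L^1$ as $\varepsilon\downarrow0$, by dominated convergence. Being bounded in $H^1$, it tends to zero weakly in $H^1$. This is a contradiction.
\end{proof}

\subsection{Local estimate for a pair of solutions}
Assume ($\mathbf R$). Let $X$, $Y$ solve $dX=\sigma(X)dW$ and $dY=\sigma(Y)dW$, where the law $\nu$ of $Y_0$ is in $H^{-1}$ and $X_0-Y_0$ is non-random. Put $Z:=X-Y$. By ($\mathbf R$), $R:=|Z|$ is a separation process with $\beta=|\sigma(X)-\sigma(Y)|^2$.

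Let $\varkappa(h):=c_d|h|^{1-d}e^{-|h|}$, normalized by $\int\varkappa=1$. Fix $0<\tau\leq\frac14$ and put
$$
\Gamma_k(y,z):=|\delta_z\sigma_k(y)|^2,\qquad\bar\Gamma_k(y,z):=\int\varkappa(h)\Gamma_k(y+r_kh,z)\,dh,
$$
$$
\underline V_{k,z}(y):=r_k^{-2}\inf_{|z'-z|\leq\tau r_k}(\Gamma_k+\bar\Gamma_k)(y,z').
$$

\begin{proposition}
\label{prop_loc}
For every $k\geq0$ and $r_k/2\leq|z|\leq r_k$ there is $p\in H^1$ such that
$$
p\geq\big[\mathbf 1_{\{|Z-z|\leq\tau r_k/2\}}\big],\qquad\|p\|^2+\langle\underline V_{k,z},p^2\rangle\leq C\big(e_k+\mathbf 1_{A_k}(Z_0)\|\nu\|_{H^{-1}}^2\big).
$$
\end{proposition}

\begin{proof}
Write $r=r_k$, $\Gamma=\Gamma_k$, $\bar\Gamma=\bar\Gamma_k$.

Step 1. For $0\leq j\leq d$ put
$$
\sigma^j:=(1-r^2\Delta)^{-j}\sigma,\qquad D_j:=\sigma^j(X)-\sigma^j(Y).
$$
Then $|D_0|^2=\beta$ and $|D_d|^2=\Gamma(Y,Z)$. For $j\geq1$, the function $\sigma^j$ is bounded and Lipschitz, lies in every $W^{2,l}_\loc$, $l<\infty$, and satisfies $r^2\Delta\sigma^j=\sigma^j-\sigma^{j-1}$. By the It\^{o}-Krylov formula \cite[Sect.\ 2.10]{K0},
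$$
\drift D_j=\frac1{2r^2}\Big(s(Y)^2(D_j-D_{j-1})+\big(s(X)^2-s(Y)^2\big)(\sigma^j-\sigma^{j-1})(X)\Big).
$$
Since $s^2=|\sigma|^2/d$, we have $|s(X)^2-s(Y)^2|\leq C|D_0|$. Let $\eta_j$ be the diffusion coefficient of $D_j$. Then
\begin{equation}
\label{Dj}
\drift|D_j|^2\geq r^{-2}\big(c|D_j|^2-C|D_{j-1}|^2-C\beta\big)+|\eta_j|^2,
\end{equation}
and the diffusion coefficient of $|D_j|^2$ has norm at most $C|\eta_j|$.

Step 2. The integrable kernel $\mathcal K(h):=c_d\int_{|h|}^\infty t^{1-d}e^{-t}dt$ satisfies $|\nabla\mathcal K|=\varkappa$, and $\Delta\mathcal K$ equals $\varkappa$ minus the unit mass at $0$. Put
$$
\Theta(y,z):=\int\mathcal K(h)\Gamma(y+rh,z)\,dh.
$$
Since $\Gamma\leq C$, $r|\nabla_z\Gamma|\leq C\Gamma^{1/2}$ and $r^2|\nabla_z^2\Gamma|\leq C$, we obtain
$$
r^2\Delta_y\Theta=\bar\Gamma-\Gamma,\qquad r|\nabla_y\Theta|+r^2|\nabla_y\nabla_z\Theta|\leq C\bar\Gamma^{\frac12},\qquad\Theta+r|\nabla_z\Theta|+r^2|\nabla_z^2\Theta|\leq C.
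$$
Below, $\Theta$, $\Gamma$ and $\bar\Gamma$ are evaluated at $(Y,Z)$. As $dZ=D_0\,dW$, It\^{o}'s formula gives
\begin{equation}
\label{Theta}
\drift\Theta\geq r^{-2}\big(c\bar\Gamma-C|D_d|^2-C\beta\big).
\end{equation}
The squared norm of the diffusion coefficient of $\Theta$ is at most $Cr^{-2}(\bar\Gamma+\beta)$.

For a small constant $a_0>0$ consider the bounded process
$$
\Phi:=\sum_{j=1}^da_0^j|D_j|^2+a_0^{d+1}\Theta,
$$
and let $\eta$ be its diffusion coefficient. Adding \eqref{Dj} and \eqref{Theta}, we get, with some $c_1>0$,
\begin{equation}
\label{Phi}
\drift\Phi\geq2c_1\big(r^{-2}(\Gamma+\bar\Gamma)+|\eta|^2\big)-Cr^{-2}\beta.
\end{equation}

Step 3. Take $\chi_0\in C_c^\infty(B_1)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $B_{1/2}$. Put
$$
\chi:=\chi_0\Big(\frac{Z-z}{\tau r}\Big)^2\leq I_k,\qquad b:=r^{-2}\beta I_k.
$$
The drift of $\chi$ is $O(b)$, and the squared norm of its diffusion coefficient is $O(\chi b)$. For small $a>0$, the weight $\Psi:=\chi(1-a\Phi)$ satisfies $\chi/2\leq\Psi\leq\chi$. So $q_\Psi$ is comparable to $[\chi]$. By \eqref{Phi} and Young's inequality for the cross-variation, the coefficients of $\Psi$ satisfy
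$$
\kappa\geq c_1a\chi\big(\underline V_{k,z}(Y)+|\eta|^2\big)-Cb,\qquad|\xi|^2\leq\chi\big(Cb+2a^2\chi|\eta|^2\big).
$$
Therefore $|[\Sigma\xi]|^2\leq Cq_\Psi\big([b]+a^2[\chi|\eta|^2]\big)$, with $C$ independent of $a$. Also, $\langle[b],q_\Psi\rangle\leq Ce_k$. Taking $\varphi=q_\Psi$ in \eqref{fp}, we find
$$
\tfrac12\|q_\Psi\|_0^2+c_1a\big\langle\underline V_{k,z}[\chi]+[\chi|\eta|^2],q_\Psi\big\rangle\leq\langle\nu_\Psi,q_\Psi\rangle+Ce_k+Ca^2\langle[\chi|\eta|^2],q_\Psi\rangle.
$$
Fix $a$ so small that the last term is absorbed by the left-hand side. Since $\nu_\Psi\leq\mathbf 1_{A_k}(Z_0)\nu$, the function $p:=4\Lambda^2q_\Psi$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm1}(\textit{i}): equivalence of the tests}

Let $Y=Y_0+B$, where $B$ consists of the first $d$ coordinates of $W$, and $Y_0$ is an independent standard Gaussian vector. The function $\theta(y,\cdot)^2$ is bounded and locally Lipschitz on $]0,\infty[$, uniformly in $y$. So, for $\varepsilon>0$, the equation
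$$
(R_t^\varepsilon)^2=\varepsilon^2+\int_0^t\theta(Y_u,R_u^\varepsilon)^2du
$$
has a unique solution. It is adapted, increases with $\varepsilon$, and dominates every solution of \eqref{ode} with $x=Y_0$. For a.e.\ $u$ the point $Y_u$ is a Lebesgue point of $\sigma$, and then $\theta(Y_u,\cdot)$ is continuous at $0$. Hence $R^0:=\lim_{\varepsilon\downarrow0}R^\varepsilon$ is the maximal solution of \eqref{ode}. Thus $\sigma$ passes the Osgood test if and only if $R^0\equiv0$ a.s. All $R^\varepsilon$, $\varepsilon\geq0$, are separation processes with $\zeta=0$.

1.~Assume that $\sigma$ passes the Wiener test. We have $\beta J_k\leq2^dr_k^2V_k(Y)$, so Proposition \ref{prop_conf} with $X=Y$ gives $R^0\equiv0$.

2.~Assume that $R^0\equiv0$. By Proposition \ref{prop_esc}, it suffices to verify \eqref{lower} for $U=V$. Take a smooth $0\leq\chi\leq1$, equal to $1$ on $[\frac14,1]$ and supported in $[\frac1{16},4]$. The weight $\Psi=\chi((R^\varepsilon)^2/r_k^2)$ satisfies $J_k\leq\Psi\leq I_k$, $\xi=0$ and $|\kappa|\leq Cr_k^{-2}\beta I_k$. Put $\bar p_k:=[\Psi]=2q_\Psi$. Then \eqref{fp} with $\varphi=q_\Psi$ gives
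$$
\|\bar p_k\|^2\leq Ce_k+C\mathbf 1_{\{r_k/4\leq\varepsilon\leq2r_k\}}.
$$
Next, $\beta I_k\geq cr_k^2V_{k+2}(Y)I_k$, so $\langle V_{k+2},\bar p_k^2\rangle\leq Ce_k$. By Lemma \ref{lem_V}(b), $\E^V_k\leq C\E^V_{k+2}$. Now \eqref{lower} follows from Proposition \ref{prop_energy}. \hfill\qed

\section{Proof of Theorem \ref{thm1}(\textit{ii}): strong existence}

Let $\nu\in H^{-1}$ be a probability measure, and let $(X,Y,W)$ have law $\int\mathbf Q_x\,\nu(dx)$. Put $D:=\sigma(X)-\sigma(Y)$ and
$$
R_t^2:=|X_t-Y_t|^2+2\int_0^t|D_u|^2du.
$$
Then $\beta=3|D|^2$ and $|\zeta|^2\leq4|X-Y|^2|D|^2\leq\frac43R^2\beta$. So $R$ is a separation process, whether or not ($\mathbf R$) holds. Since $|X-Y|\leq R$, Lemma \ref{lem_V}(a) gives \eqref{upper}. By Proposition \ref{prop_conf}, $X=Y$ a.s., that is, $\nu(\mathcal N_\infty)=0$.

A Borel set of positive Newtonian capacity carries a probability measure in $H^{-1}$. Hence $\mathcal N_\infty$ has zero capacity, and the assertion follows from Section \ref{weak_sect}. \hfill\qed

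\section{Proof of Theorem \ref{thm1}(\textit{iii}): nonexistence}

We first prove a statement that does not use ($\mathbf N$).

\begin{proposition}
\label{prop_nec}
Assume {\rm($\mathbf R$)}, and assume that \eqref{sde} has a strong solution on $[0,T]$ for some $x$ and some $T>0$. Let $U$ be a sequence of bounded non-negative functions such that, for some $0<\tau\leq\frac14$,
\begin{equation}
\label{dom}
\E_k^U[\varphi]\leq C\big(\|\varphi\|^2+\langle\underline V_{k,z},\varphi^2\rangle\big)\quad\text{for all }k\geq0,\ r_k/2\leq|z|\leq r_k,\ \varphi\in H^1.
\end{equation}
Then $U$ passes the Wiener test.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_01}, $F(x,W)$ solves \eqref{sde} for a.e.\ $x$. Let $Y_0$ be a standard Gaussian vector independent of $W$, let $v$ be a unit vector, and put
$$
Y:=F(Y_0,W),\qquad X^\varepsilon:=F(Y_0+\varepsilon v,W),\qquad R^\varepsilon:=|X^\varepsilon-Y|.
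$$
Translations in $x$ are continuous on $L^1_\loc(\R^d;L^1(\Omega))$. Hence $R_t^\varepsilon\to0$ in probability for every $t$.

Cover the annulus $r_k/2\leq|z|\leq r_k$ by balls of radius $\tau r_k/2$ centred in it, their number being independent of $k$. Let $\bar p_k^{\,\varepsilon}$ be the sum of the functions that Proposition \ref{prop_loc} provides for the centres. Then $\bar p_k^{\,\varepsilon}\geq[J_k^\varepsilon]$ and, by \eqref{dom},
$$
\E_k^U[\bar p_k^{\,\varepsilon}]\leq C\big(e_k^\varepsilon+\mathbf 1_{A_k}(\varepsilon v)\big).
$$
The indicator is non-zero for at most four values of $k$. So Proposition \ref{prop_energy} gives \eqref{lower}, and Proposition \ref{prop_esc} applies.
\end{proof}

To prove (\textit{iii}), it remains to deduce \eqref{dom} for $U=V$ from ($\mathbf N$). If $|z|\leq r_k$ and $|z'-z|\leq\tau r_k$, then $|\delta_z\sigma_k|\leq|\delta_{z'}\sigma_k|+\tau r_kG_k$. Hence
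$$
r_k^{-2}|\delta_z\sigma_k|^2\leq2\underline V_{k,z}+2\tau^2G_k^2.
$$
By ($\mathbf N$) and Lemma \ref{lem_V}(c), for $r_k/2\leq|z|\leq r_k$,
$$
\E_k^V[\varphi]\leq(N+1)\|\varphi\|^2+2N\langle\underline V_{k,z},\varphi^2\rangle+CN\tau^2\E_k^V[\varphi],
$$
with $C$ independent of $\tau$. Choosing $\tau$ so that $CN\tau^2\leq\frac12$, we obtain \eqref{dom}. \hfill\qed

\section{Proof of Theorem \ref{thm2}}

(\textit{i}) Let $\{\mu_k\}$ be admissible, so that $\mu_k\to\mu\neq0$ in $H^{-1}$. Choose a ball $B$ and $\varphi\in C_c^\infty(B)$ with $\langle\mu,\varphi\rangle=2$. For all large $k$,
$$
\|\mu_k\|_{V,k}^2\geq\frac{\langle\mu_k,\varphi\rangle^2}{\E_k^V[\varphi]}\geq c\Big(1+\int_BV_k\,dx\Big)^{-1}.
$$
So the series \eqref{wiener} diverges.

(\textit{ii}) Put $U_k(y):=r_k^{-2}\sup_{|x-y|\leq r_k}\underline\theta_k(x)^2$ and $\tau=\frac14$. The kernel $\varkappa$ is bounded from below on $B_{M+1}$. Hence $\bar\Gamma_k(y,z')\geq cr_k^2U_k(y)$ for all $z'\in A_k$, and \eqref{dom} holds. By Proposition \ref{prop_nec}, $U$ passes the Wiener test.

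Suppose that the series \eqref{wolff} converges for some $\mu$ and $k_0$. Since $\underline\theta_k\leq C$, the measure $\mu$ has finite Newtonian energy, so $w:=(1-\Delta)^{-1}\mu\in H^1$. For $k\geq k_0$ define the densities
$$
\mu_k(y):=\mu(B_{r_k/2}(y))\Big/\int_{B_{r_k/2}}e^{x_1}dx,
$$
and put $\mu_k:=\mu_{k_0}$ for $k<k_0$. As $(1-\Delta)w\geq0$ and $(1-\Delta)e^{x_1}=0$, the ratio of the mean of $w$ over $\partial B_r(y)$ to the mean of $e^{x_1}$ over $\partial B_r(0)$ is non-increasing in $r$. The same is then true for means over balls. So the potentials of $\mu_k$ increase. They converge to $w$ in $H^1$, and thus $\{\mu_k\}$ is admissible. By Fubini's theorem, for $k\geq k_0$,
$$
\|\mu_k\|_{U,k}^2\leq\int\frac{\mu_k^2}{U_k}dy\leq\frac C{r_k^{2d}}\int\!\!\int_{B_{r_k/2}(x)}\frac{\mu(B_{r_k/2}(y))}{U_k(y)}\,dy\,\mu(dx)\leq C\int\frac{\mu(B_{r_k}(x))}{r_k^{d-2}\underline\theta_k(x)^2}\,\mu(dx).
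$$
So $U$ fails the Wiener test, a contradiction. \hfill\qed

\begin{proof}[Proof of Corollary \ref{cor1}]
If (\textit{i}) fails, then $\sum_{k\geq k_0}r_k^2\underline\theta_k^{-2}$ is bounded on a bounded set of positive measure, for some $k_0$. The Lebesgue measure on this set violates \eqref{wolff}.

If (\textit{ii}) fails, then for some $n$ the closed set where $\underline\theta_k\geq r_k^\alpha/n$ for all $k\geq n$ carries a probability measure $\mu$ with $\iint|x-y|^{-(d-2+2\alpha)}\mu(dx)\mu(dy)<\infty$. This energy dominates, up to a constant, the series \eqref{wolff} with $k_0=n$.
\end{proof}

\appendix

\section{Verification of the examples}
\label{app}

\subsection*{Example 2}
Put $E_k:=c_0^2+\dots+c_k^2$. Let $f=\sum_\xi f_\xi e^{i\xi\cdot x}$ be an absolutely convergent series, where $\xi$ runs over the coordinate unit vectors multiplied by $\pm2^j$, $j\geq0$. Assume that $|f_\xi|\leq Cc_j$ for $|\xi|=2^j$, and put $m_f^2:=\sum|f_\xi|^2$. For $\xi\neq\xi'$ we have $|\xi-\xi'|\geq\frac12(|\xi|\vee|\xi'|)$ and
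$$
|\langle e^{i(\xi-\xi')\cdot x},\varphi^2\rangle|\leq2|\xi-\xi'|^{-1}\|\varphi\|_2\|\nabla\varphi\|_2.
$$
Since $\sum_jc_j2^{-j}\sqrt{j+1}<\infty$, it follows that
\begin{equation}
\label{four}
\big|\langle|f|^2,\varphi^2\rangle-m_f^2\|\varphi\|_2^2\big|\leq Cm_f\|\varphi\|_2\|\nabla\varphi\|_2\leq\tfrac12m_f^2\|\varphi\|_2^2+C\|\nabla\varphi\|_2^2.
\end{equation}

Apply this to $f=r_k^{-1}\delta_zs$ and to $f=r_k^{-1}\delta_z(g_{r_k}*s)$, where $|z|\leq2r_k$. In both cases $|f_\xi|\leq Cc_j(1\wedge2^{k-j})$, so $m_f^2\leq CE_k$. If $z\in A_k$, the terms with $j\leq k$ give $m_f^2\geq cE_k$. By \eqref{four}, ($\mathbf N$) holds, and $\E_k^V[\varphi]$ is comparable to $E_k\|\varphi\|_2^2+\|\varphi\|^2$.

If $\sum E_k^{-1}<\infty$, the series \eqref{wiener} converges for $\mu_k=g$. Otherwise Theorem \ref{thm2}(\textit{i}) applies. The lower bound on $\E_k^V$ only needs the increments with $|z_1|\geq r_k/2$, so it also holds for the coefficient in Remark \ref{sharp_rem}.

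\subsection*{Example 3}
Write $d_K:=\dist(\cdot,K)$. Outside $K$ we have $|s-1|\leq Cd_K^\alpha$ and $|\nabla s|\leq Cd_K^{\alpha-1}$. Hence
\begin{equation}
\label{whitV}
V_k\leq C(d_K\vee r_k)^{2\alpha-2}.
\end{equation}
The function $\tilde s(y):=\ell_Q^{-\alpha}(s(x_Q+\ell_Qy)-1)$ equals $\varepsilon\psi$ on the unit cube centred at $0$, and $|\tilde s(y)|\leq C(1+|y|)$. So $\nabla(g_t*\tilde s)\to\varepsilon\nabla\psi$ as $t\downarrow0$, uniformly on $B_{1/3}$ and uniformly in $Q$. Consequently there is $L$ with the following property: if $Lr_k\leq\ell_Q\leq1$ and $z\in A_k$, then
\begin{equation}
\label{whitlow}
r_k^{-1}|\delta_z\sigma_k|\geq c\ell_Q^{\alpha-1}\quad\text{on a ball of radius }c\ell_Q\text{ contained in }Q.
\end{equation}
By porosity, if $M$ is large and $Mr_k\leq1$, then every ball $B_{Mr_k}(x)$, $x\in K$, contains such a cube.

The cubes with $Lr_k\leq\ell_Q\leq1$, together with a family of these balls having bounded overlap, cover $\R^d$ up to a set where $V_k\leq C$. On each cube and each ball, \eqref{whitV}, \eqref{whitlow} and the Poincar\'{e} inequality give the local version of ($\mathbf N$). Summing, we obtain ($\mathbf N$); the finitely many $k$ with $Mr_k>1$ are trivial.

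Estimate \eqref{whitlow} also gives $\underline\theta_k\geq cr_k^\alpha$ on $K$ for large $k$. By Corollary \ref{cor1}(\textit{ii}), there is no strong solution if $K$ has positive capacity for the kernel $|y|^{-(d-2+2\alpha)}$. In that case the tests fail by Theorem \ref{thm1}(\textit{ii}). This covers $\alpha=0$ with $K$ of positive Newtonian capacity, and Ahlfors regular $K$ with $D>d-2+2\alpha$.

If $\alpha=0$ and $K$ has zero capacity, a solution starting outside $K$ never reaches $K$. It is strong because $\sigma$ is locally Lipschitz outside $K$, so $\sigma$ passes the tests by Theorem \ref{thm1}(\textit{iii}). Finally, if $K$ is Ahlfors regular with $D\leq d-2+2\alpha$, then \eqref{whitV} gives
$$
\int_BV_k\,dx\leq C_B\sum_{j=0}^k2^{j(D-d+2-2\alpha)}\leq C_B(k+1),
$$
and Theorem \ref{thm2}(\textit{i}) applies.

\begin{thebibliography}{99}

\bibitem[B]{B} M.\,T.\,Barlow, One-dimensional stochastic differential equations with no strong solution, \textit{J. London Math. Soc.} \textbf{26} (1982), 335--347.

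\bibitem[BK]{BK} S.\,E.\,Boutiah and D.\,Kinzebulatov, Strong solutions of SDEs with critical discontinuities in diffusion coefficients, arXiv:2608.28528.

\bibitem[CJ]{CJ} N.\,Champagnat and P.-E.\,Jabin, Strong solutions to stochastic differential equations with rough coefficients, \textit{Ann. Probab.} \textbf{46} (2018); arXiv:1303.2611.

\bibitem[C]{C} A.\,S.\,Cherny, On the uniqueness in law and the pathwise uniqueness for stochastic differential equations, \textit{Theory Probab. Appl.} \textbf{46} (2002), 406--419.

\bibitem[HR]{HR} E.\,Hess-Childs and K.\,Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

\bibitem[KM]{KM} D.\,Kinzebulatov and K.\,R.\,Madou, Strong solutions of SDEs with singular (form-bounded) drift via R\"{o}ckner-Zhao approach, preprint, 2023.

\bibitem[K0]{K0} N.\,V.\,Krylov, \textit{Controlled Diffusion Processes}, Springer, 1980.

\bibitem[K1]{K1} N.\,V.\,Krylov, On strong solutions of It\^{o}'s equations with $a\in W^1_d$ and $b\in L_d$, arXiv:2007.06040.

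\bibitem[K2]{K2} N.\,V.\,Krylov, On strong solutions of It\^{o}'s equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$, arXiv:2111.13795.

\bibitem[L]{L} N.\,S.\,Landkof, \textit{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem[LR]{LR} Y.\,Le Jan and O.\,Raimond, Integration of Brownian vector fields, \textit{Ann. Probab.} \textbf{30} (2002), 826--873.

\bibitem[LZ]{LZ} D.\,Luo and G.\,Zhao, Strong solvability and its failure for critical SDEs, arXiv:2610.41128.

\bibitem[RZ]{RZ} M.\,R\"{o}ckner and G.\,Zhao, SDEs with critical time dependent drifts: strong solutions, \textit{Probab. Theory Related Fields} (2025).

\bibitem[S]{S} J.\,M.\,Swart, A 2-dimensional SDE whose solutions are not unique, \textit{Electron. Commun. Probab.} \textbf{6} (2001), 67--71.

\bibitem[VK]{VK} A.\,Yu.\,Veretennikov and N.\,V.\,Krylov, On explicit formulas for solutions of stochastic equations, \textit{Math. USSR Sb.} \textbf{29} (1976), 239--256.

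\bibitem[WY]{WY} S.\,Watanabe and T.\,Yamada, On the uniqueness of solutions of stochastic differential equations II, \textit{J. Math. Kyoto Univ.} \textbf{11} (1971), 553--563.

\bibitem[YW]{YW} T.\,Yamada and S.\,Watanabe, On the uniqueness of solutions of stochastic differential equations, \textit{J. Math. Kyoto Univ.} \textbf{11} (1971), 155--167.

\bibitem[ZK]{ZK} A.\,K.\,Zvonkin and N.\,V.\,Krylov, On strong solutions of stochastic differential equations, \textit{Selecta Math. Soviet.} \textbf{1} (1981), 19--61.

\end{thebibliography}

\end{document}
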